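\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\AG}{\mathfrak{A}}
\newcommand{\SG}{\mathfrak{S}}
\newcommand{\mg}{\mathfrak{m}}

\title[Finite subgroups with maximal Jordan constant]{Finite subgroups of the space Cremona group with maximal Jordan constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

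\begin{document}

\begin{abstract}
Prokhorov and Shramov proved that a finite group of birational automorphisms of a rationally connected threefold in characteristic zero has a normal abelian subgroup of index at most $107\,495\,424$. For rational surfaces, Yasinsky found the optimal bound, which is $7\,200$. In this paper we find the optimal bound for threefolds: it is $1\,296\,000$, and this is the Jordan constant of the complex Cremona group of rank three. Up to conjugacy, only two groups require an index larger than $432\,000$. Both act on $\PP^1\times\PP^1\times\PP^1$ and contain $\AG_5\times\AG_5\times\AG_5$. We also determine the fields over which the Cremona group attains the bound.
\end{abstract}

\maketitle

\section{Introduction}

The Cremona group $\Cr_n(k)$ is the group of birational automorphisms of $\PP^n$ over a field $k$, which will always have characteristic zero. To a finite group $G$ one attaches the number
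$$
j(G)=\min\{[G:A]~|~A\text{ is a normal abelian subgroup of }G\}.
$$
Following Popov~\cite{popov}, the \emph{Jordan constant} $J(\Gamma)$ of a group $\Gamma$ is the supremum of $j(G)$ over its finite subgroups $G$. Jordan's theorem says that $J(\GL_n(\CC))$ is finite, and its value was found by Collins~\cite{collins}. Serre~\cite{serre} proved that $J(\Cr_2(k))$ is finite and raised the same question in higher rank. Yasinsky~\cite{yasinsky} then showed that $J(\Cr_2(\CC))=7\,200$, and Zaitsev~\cite{zaitsev} treated arbitrary fields of characteristic zero. Finiteness in every rank follows from the work of Prokhorov--Shramov~\cite{PS16} and Birkar~\cite{birkar}, but the exact value has remained unknown from rank three on (see the survey~\cite{survey}).

The best estimate in rank three is due to Prokhorov and Shramov~\cite[Theorem~1.2.4]{PS17}. They proved that a finite group acting faithfully on a rationally connected threefold has an abelian subgroup, not necessarily normal, of index at most $10\,368$, and that this is optimal. They deduced that $J(\Cr_3(k))\le 10\,368^2=107\,495\,424$.

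In Theorem~\ref{jordan} we prove that
$$
J(\Cr_3(\CC))=1\,296\,000=6\cdot 60^3,
$$
and that this number bounds $J(\Bir(X))$ for every rationally connected threefold $X$. The main step is Theorem~\ref{main}, which classifies the finite groups $G\subset\Bir(X)$ with $j(G)>432\,000$. There are two of them, both acting on $\PP^1\times\PP^1\times\PP^1$:
$$
j(\AG_5^3\rtimes\AG_3)=648\,000,\qquad j(\AG_5^3\rtimes\SG_3)=1\,296\,000.
$$
The threshold is attained by $\AG_5^3\rtimes\SG_2$, so we obtain the three largest values of $j$. We also show that $J(\Cr_3(k))=1\,296\,000$ if and only if $5$ is a square and $-1$ is a sum of two squares in $k$.

The outline of the proof is that of~\cite{simple} and~\cite{PS17}: one reduces to Mori fibre spaces, and on a singular Fano threefold one studies the stabilizer of a singular point. The estimates of~\cite{PS17} are too large to be squared, and we work instead with the Chermak--Delgado measure itself~\cite{CD}. It passes to subgroups of finite index at a quadratic cost, but it is much smaller than the square of the index of an abelian subgroup when the centre is large. This is enough for all singular points except ordinary double points with a very large stabilizer. On intersections of quadrics we exclude these in Proposition~\ref{node}, by a parity argument on a curve section. Fibrations are treated with invariant valuations. The proof uses the known classification results on Fano threefolds and on linear groups of degree at most $5$, and no computer calculation.

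\medskip

\noindent{\sc Notation - } The ground field is $\CC$, except in section~\ref{sec:final}. For a finite group $G$, we denote by $Z(G)$ its centre, by $C_G(U)$ the centralizer of a subgroup $U$, and by $a(G)$ the smallest index of an abelian subgroup. A finite subgroup of $\PGL_2(\CC)$ is cyclic, dihedral (we include the group $(\ZZ/2)^2$), or isomorphic to $\AG_4$, $\SG_4$ or $\AG_5$. It has a cyclic subgroup of index at most $12$, and of index at most $2$ in the first two cases. Recall that a finite group of automorphisms of a variety which fixes a point acts faithfully on the Zariski tangent space at that point.

We fix a subgroup $I\simeq\AG_5$ of $\PGL_2(\overline{\QQ})$ and we set $Y=\PP^1\times\PP^1\times\PP^1$. For a subgroup $T$ of $\SG_3$, we set
$$
G_T=I^3\rtimes T\ \subset\ \PGL_2(\CC)^3\rtimes\SG_3=\Aut(Y).
$$

\section{Finite groups acting on rationally connected threefolds}

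This section contains the group theory that we need, followed by the classification theorem. For a finite group $G$, we set
$$
c(G)=\min_{U\subset G}\ [G:U]\cdot[G:C_G(U)],
$$
where $U$ runs over all subgroups. Among the subgroups which realize the minimum there is a smallest one, and it is abelian (Chermak--Delgado~\cite{CD}, see~\cite[Corollary~1.45]{isaacs}). So $G$ has a characteristic abelian subgroup of index at most $c(G)$.

\begin{lemma}\label{cd}
Let $H$ be a subgroup and $N$ a normal subgroup of a finite group $G$.
\begin{enumerate}
\item $j(G)\le[G:N]\,c(N)$. In particular $j(G)\le c(G)$.
\item $c(G)\le a(G)^2$ and $c(G)\le[G:Z(G)]$.
\item $c(H)\le c(G)\le[G:H]^2c(H)$ and $c(G/N)\le c(G)$.
\item $c(G_1\times G_2)\le c(G_1)c(G_2)$ for finite groups $G_1$, $G_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
A characteristic subgroup of $N$ is normal in $G$, which gives (1). For the rest, note that $c(G)$ is the minimum of $[G:U][G:V]$ over pairs of subgroups which centralize each other. For (2), take $U=V$ abelian, or $(U,V)=(Z(G),G)$. Such pairs can be intersected with $H$, mapped to $G/N$, viewed in a larger group, or multiplied together. This gives (3) and (4).
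\end{proof}

We will use this lemma without further mention.

\begin{lemma}\label{linear}
Let $G$ be a finite subgroup of $\GL_n(\CC)$ or $\PGL_n(\CC)$, with $n\le5$. Then $c(G)\le c_n$, where
$$
c_1=1,\qquad c_2=60,\qquad c_3=360,\qquad c_4=c_5=25\,920.
$$
If $n=2$ and the image of $G$ in $\PGL_2(\CC)$ is cyclic or dihedral, then $c(G)\le4$.
\end{lemma}

\begin{proof}
Taking preimages in $\SL_n(\CC)$, we may assume that $G\subset\GL_n(\CC)$. By~\cite{collins}, we have $J(\GL_n(\CC))=c_n$. If $G$ is primitive, its normal abelian subgroups are central, so $c(G)\le[G:Z(G)]\le c_n$. Otherwise we use induction on $n$. If $G$ is reducible, then $c(G)\le c_pc_{n-p}$ for some $0<p<n$. If $G$ permutes $m\ge2$ blocks transitively, then $c(G)\le(m!)^2c_{n/m}^m$. All these numbers are at most $c_n$. In the last statement, $G$ has an abelian subgroup of index at most $2$.
\end{proof}

\begin{lemma}\label{quadric}
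Let $V$ be a vector space of dimension $4$ and let $H\subset\GL(V)$ be a finite group which preserves a non-zero quadratic form $q$ up to scalars. Then $c(H)\le7\,200$. If $c(H)>360$, then $H$ acts irreducibly on $V$ and on $\Sym^2V^*/\CC q$, and $-\mathrm{Id}$ is a commutator in $H$.
\end{lemma}

\begin{proof}
If $q$ is degenerate, its kernel has an $H$-stable complement. This gives $c(H)\le360$ when $q$ has rank $1$ or $3$. In rank $2$, the group permutes the two isotropic lines of the complement, so $c(H)\le4\cdot60$.

Assume that $q$ has rank $4$ and write $V=V_1\otimes V_2$, so that $\{q=0\}=\PP(V_1)\times\PP(V_2)$. Let $H_0\subset H$ be the subgroup of index at most $2$ which preserves both rulings. Let $\bar H_0\subset\PGL(V_1)\times\PGL(V_2)$ be its image, and $F_1$, $F_2$ the two projections of $\bar H_0$. If $H\ne H_0$, then $F_1\simeq F_2$. The group $H_0$ is a quotient of a finite subgroup of $\CC^\times\times\tilde F_1\times\tilde F_2$, where $\tilde F_i\subset\SL(V_i)$ is the preimage of $F_i$. So if one of the $F_i$ is cyclic or dihedral, we get $c(H)\le4\cdot60$ when $H=H_0$, and $c(H)\le2^2\cdot4\cdot4$ otherwise.

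We are left with $F_1,F_2\in\{\AG_4,\SG_4,\AG_5\}$. Since scalars are central, we have $c(H)\le2|\bar H_0|\le7\,200$. Assume that $c(H)>360$, so that $|\bar H_0|>180$. By Goursat's lemma, $\bar H_0$ is a fibre product of $F_1$ and $F_2$ over a common quotient $Q$. If $|Q|\ge3$, then $F_1\simeq F_2$ and $|\bar H_0|$ is at most $48$, $96$ or $60$ respectively. Hence $|Q|\le2$ and $\bar H_0$ contains $\AG_4\times\AG_4$. The binary tetrahedral group is irreducible on $V_i$ and on $\Sym^2V_i^*$. So $H$ is irreducible on $V$ and on $\Sym^2V^*/\CC q\simeq\Sym^2V_1^*\otimes\Sym^2V_2^*$. Finally, any lifts to $H$ of two distinct involutions of $\AG_4\times1$ have commutator $-\mathrm{Id}$.
\end{proof}

\begin{example}\label{example}
A normal abelian subgroup of $G_T$ meets $I^3$ trivially, hence centralizes it, hence is trivial. So $j(G_T)=|G_T|=216\,000\cdot|T|$.
\end{example}

We can now state the classification.

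\begin{theorem}\label{main}
Let $X$ be a rationally connected threefold and let $G$ be a finite subgroup of $\Bir(X)$. Then exactly one of the following holds:
\begin{enumerate}
\item $j(G)\le432\,000$;
\item $j(G)=648\,000$, and a birational map $X\dashrightarrow Y$ conjugates $G$ to $G_{\AG_3}$;
\item $j(G)=1\,296\,000$, and a birational map $X\dashrightarrow Y$ conjugates $G$ to $G_{\SG_3}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We give here the reduction to the cases treated in the next four sections. By the equivariant minimal model program (see~\cite[\S4]{simple}), we may assume that $X$ is projective with terminal singularities, that $G$ acts biregularly, that $G$-invariant Weil divisors are $\QQ$-Cartier, and that one of the following holds:
\begin{enumerate}
\item[(a)] $X$ has an equivariant morphism onto a rational surface, whose general fibre is $\PP^1$;
\item[(b)] $X$ has an equivariant morphism onto $\PP^1$, whose general fibre is a smooth del Pezzo surface;
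\item[(c)] $-K_X$ is ample and $\Pic(X)^G$ has rank $1$.
\end{enumerate}
In cases (a) and (b), we have $j(G)\le432\,000$ by Propositions~\ref{conic} and~\ref{dp}. In case (c), the same bound holds if $X$ is not Gorenstein (Proposition~\ref{nongor}), or if $X$ is Gorenstein of Picard number one (Proposition~\ref{rank1}). In the remaining case we conclude by Proposition~\ref{rank2} and Example~\ref{example}.
\end{proof}

\section{Conic bundles and del Pezzo fibrations}

\subsection{Places}
By a \emph{place} of a variety $X$ we mean a valuation ring of $\CC(X)$ which contains $\CC$ and has residue field $\CC$. If a finite group $G$ acts on $X$, we denote by $v(G,X)$ the smallest length of an orbit of places. The next lemma is a valuative form of the usual fixed point argument.

\begin{lemma}\label{places}
Let $G$ be a finite group acting on a variety $X$.
\begin{enumerate}
\item If the action is faithful, then $a(G)\le v(G,X)$.
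\item If $G$ acts through an abelian group and fixes a smooth point, then it fixes a place.
\item If $X\to X'$ is equivariant, dominant and generically finite of degree $\delta$, then $v(G,X)\le\delta\,v(G,X')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $H$ be the stabilizer of a place. Being finite, it acts trivially on the ordered value group. So for $f\in\CC(X)^\times$, the residue of $h(f)/f$ defines a character of $H$. An element $h\ne1$ has an eigenfunction with eigenvalue different from $1$, so these characters have no common kernel. Hence $H$ is abelian.

(2) Choose local coordinates which are eigenfunctions, and take the valuation given by the lexicographically smallest exponent in the Taylor expansion.

(3) A place of $X'$ has at least one and at most $\delta$ extensions to $\CC(X)$, and they are places.
\end{proof}

\begin{lemma}\label{fibration}
Let $G$ be a finite group acting faithfully on $X$, and let $X\to B$ be an equivariant morphism whose generic fibre is a smooth conic. Let $K$ be the kernel of the action on $B$. If $K\ne1$, then $v(G,X)\le12\,v(G,B)$, and if $|K|>60$, then $v(G,X)\le2\,v(G,B)$. In all cases, $a(G)\le12\,v(G,B)$.
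\end{lemma}

\begin{proof}
If $K=1$, apply Lemma~\ref{places}(1) to $B$. Otherwise, consider the geometric points of the generic fibre whose stabilizer in $K$ has the largest possible order. Their number $d$ is $6$, $8$, $6$, $12$ for $K\simeq(\ZZ/2)^2$, $\AG_4$, $\SG_4$, $\AG_5$ respectively, and $d=2$ for all other $K$. They define a $G$-stable set of closed points $p_1,\dots,p_s$ of the generic fibre, with $\sum_i[\kappa(p_i):\CC(B)]=d$.

Let $\mathcal O$ be a shortest orbit of places of $B$. There are at most $d\,|\mathcal O|$ pairs $(p_i,w)$, where $w$ is an extension to $\kappa(p_i)$ of an element of $\mathcal O$, and $G$ permutes them. Composing the discrete valuation of $\CC(X)$ at $p_i$ with $w$ gives a place of $X$. Hence $v(G,X)\le d\,v(G,B)$.
\end{proof}

\begin{lemma}\label{surface}
Let $F$ be a finite group acting faithfully on a rational surface $S$.
\begin{enumerate}
\item If $S=\PP^2$, then $v(F,S)\le12$, or $F$ is primitive and $|F|\le360$.
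\item In general, $v(F,S)\le24$ or $|F|\le7\,200$. In particular, $c(F)\le7\,200$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $F$ is reducible, it fixes a point, so it embeds in $\GL_2(\CC)$ and has an abelian subgroup of index at most $12$. If it is imprimitive, it has a diagonal subgroup of index at most $6$. In both cases Lemma~\ref{places}(2) applies. A primitive group has order at most $J(\GL_3(\CC))=360$.

(2) Assume that $|F|>7\,200$. We may take $S$ smooth, projective and $F$-minimal, so it is a del Pezzo surface with $\Pic(S)^F\simeq\ZZ$ or a conic bundle~\cite{DI}. A del Pezzo surface of degree at most $5$ has at most $648$ automorphisms~\cite[\S6]{DI}. In degree $6$, a subgroup of index at most $12$ lies in the torus and fixes a point. The plane is covered by (1). If $S=\PP^1\times\PP^1$ and $F$ exchanges the rulings, then the subgroup preserving them has two isomorphic projections of order greater than $60$. These are cyclic or dihedral, so $v(F,S)\le8$.

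Finally, let $S\to\PP^1$ be an equivariant conic bundle and $K$ the kernel of the action on $\PP^1$. If $|K|>60$, Lemma~\ref{fibration} gives $v(F,S)\le2\cdot12$. Otherwise $F/K$ is cyclic or dihedral. If $K\ne1$, the same lemma gives $v(F,S)\le12\cdot2$. If $K=1$, then $F$ has a cyclic subgroup of index at most $2$, which has a fixed point by the holomorphic Lefschetz formula.
\end{proof}

\begin{remark}
Lemma~\ref{surface}(2) contains the upper bound in Yasinsky's theorem~\cite{yasinsky}. We need it for $c$ rather than for $j$.
\end{remark}

\subsection{The two kinds of fibrations}
In both propositions below, $K$ denotes the kernel of the action of $G$ on the base. It acts faithfully on a general fibre.

\begin{pro}\label{conic}
In case {\rm(a)}, we have $j(G)\le432\,000$.
\end{pro}

\begin{proof}
If $|G/K|\le7\,200$, then $j(G)\le7\,200\cdot c(K)\le7\,200\cdot60$. Otherwise $a(G)\le12\cdot24$ by Lemmas~\ref{fibration} and~\ref{surface}, so $j(G)\le288^2=82\,944$.
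\end{proof}

\begin{pro}\label{dp}
In case {\rm(b)}, we have $j(G)\le432\,000$.
\end{pro}

\begin{proof}
If $|G/K|\le60$, then $j(G)\le60\cdot c(K)\le60\cdot7\,200$ by Lemma~\ref{surface}. Otherwise $G$ has a subgroup $G^+=K\langle g\rangle$ of index at most $2$, for some $g\in G$. It is enough to show that $c(G^+)\le19\,440$.

Let $\theta$ be the automorphism of $K$ given by conjugation by $g$. Let $\Omega$ be an algebraic closure of $\CC(\PP^1)$ and let $S$ be the geometric generic fibre, a smooth del Pezzo surface over $\Omega$. Extending the action of $g$ from $\CC(\PP^1)$ to $\Omega$, we get an automorphism $\tilde g$ of the $\CC$-scheme $S$, semilinear over $\Omega$, which normalizes $K$ and induces $\theta$. There are two cases.

\medskip

\noindent{\bf Assume that $K_S^2\le5$.} Then $|K|\le648$ and $K$ acts faithfully on $\Pic(S)$, see~\cite[\S6]{DI}. The automorphism $\tilde g$ acts on $\Pic(S)$ through a Weyl group contained in $W(E_8)$, hence with order $e\le30$. So $\theta^e=1$ and $g^e$ is central in $G^+$. This gives $c(G^+)\le648\cdot30=19\,440$.

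\medskip

\noindent{\bf Assume that $K_S^2\ge6$.} Then $S\simeq S_0\times_\CC\Omega$ for a complex del Pezzo surface $S_0$. Let $\Gamma$ be the linear algebraic group $\Aut(S_0)$. Since $K$ is finite, $\Gamma$ has finitely many orbits on the variety $\mathrm{Hom}(K,\Gamma)$, by Weil's rigidity theorem~\cite{weil}. So we may choose the isomorphism in such a way that $K\subset\Gamma(\CC)$. Now $\tilde g$ is the product of an element of $\Gamma(\Omega)$ and of an automorphism of the factor $\Omega$, and the latter commutes with $K$. Hence the subvariety of $\Gamma$ formed by the elements which normalize $K$ and induce $\theta$ is non-empty. Let $\gamma_1$ be a complex point of it.

Let $D$ be the identity component of the Zariski closure of $\langle\gamma_1\rangle$. It is divisible, and it centralizes $K$ because it is connected and normalizes $K$. Choose $m\ge1$ with $\gamma_1^m\in D$ and $t\in D$ with $t^m=\gamma_1^m$. Then $\gamma=\gamma_1t^{-1}$ has finite order and induces $\theta$. Let $n$ be a common multiple of the orders of $g$ and $\gamma$. The group $K\rtimes_\theta\ZZ/n$ surjects onto $G^+$, and it embeds in $K\langle\gamma\rangle\times\ZZ/n$ by $(x,i)\mapsto(x\gamma^i,i)$. Therefore $c(G^+)\le c(K\langle\gamma\rangle)\le7\,200$ by Lemma~\ref{surface}.
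\end{proof}

\section{Non-Gorenstein Fano threefolds}

\begin{pro}\label{nongor}
Let $G$ be a finite group of automorphisms of a terminal Fano threefold $X$ which is not Gorenstein. Then $j(G)\le92\,160$.
\end{pro}

\begin{proof}
As in~\cite[\S4]{PS17}, we start from Reid's formula~\cite[\S10]{reid}
$$
-K_X\cdot c_2(X)+\sum_i\Bigl(r_i-\frac1{r_i}\Bigr)=24,
$$
where the $r_i\ge2$ are the indices of the points of the basket. Since $-K_X\cdot c_2(X)\ge0$ by~\cite[Theorem~1.2]{KMMT}, there are at most $16$ non-Gorenstein points. So the stabilizer $H$ of such a point $P$ has index at most $16$.

Let $r$ be the index of $P$. The index one cover of the germ $(X,P)$ is the universal cover away from $P$. So $H$ lifts to it, and we get an exact sequence
$$
1\longrightarrow\mu_r\longrightarrow\tilde H\longrightarrow H\longrightarrow1,
$$
where $\tilde H$ acts faithfully on the tangent space $V$ of the cover. If $\dim V=3$, then $c(H)\le360$. Otherwise $\dim V=4$. By Mori's classification (\cite{mori}, \cite[\S6]{reid}), the weights of $\mu_r$ on $V$ are then, up to order and to the choice of a generator, one of
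$$
\tfrac1r(b,-b,1,0)\ \text{ with }\gcd(b,r)=1,\qquad\tfrac13(0,2,1,1),\qquad\tfrac14(1,1,3,2).
$$
In the first two cases the subspace fixed by $\mu_r$ is a line. In the third, the subspace fixed by $\mu_2\subset\mu_4$ is a line. This line is $\tilde H$-stable, so $\tilde H\subset\GL_1(\CC)\times\GL_3(\CC)$ and again $c(H)\le360$. Hence $j(G)\le16^2\cdot360=92\,160$.
\end{proof}

\section{Gorenstein Fano threefolds of Picard number one}

In this section and the next, $(X,G)$ is as in case (c) and $X$ is Gorenstein. Its singularities are isolated hypersurface double points, and every $\QQ$-Cartier Weil divisor is Cartier~\cite[Lemma~5.1]{kawamata}. In particular, every $G$-invariant Weil divisor class is Cartier. By Namikawa~\cite[Theorems~11 and~13]{namikawa}, $X$ deforms to a smooth Fano threefold $X_s$ and
\begin{equation}\label{count}
|\mathrm{Sing}(X)|\le20-\rho(X_s)+h^{1,2}(X_s).
\end{equation}
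The deformation identifies $\Pic(X)$ with $\Pic(X_s)$, preserving the canonical class and the intersection numbers~\cite{JR}. The aim of this section is the following bound.

\begin{pro}\label{rank1}
If $\rho(X)=1$, then $j(G)\le432\,000$.
\end{pro}

Let $L$ be the ample generator of $\Pic(X)$. If the Fano index is at least $3$, then $X$ is $\PP^3$ or a quadric. If it is $2$, we set $d=L^3$, so that $h^0(L)=d+2$. If it is $1$, we write $L^3=2g-2$, so that $h^0(L)=g+2$. By the classification of smooth Fano threefolds~\cite[\S12.2]{IP} applied to $X_s$, we have $d\le5$ and $g\in\{2,\dots,10,12\}$. Moreover $h^{1,2}(X_s)\le14$ if $d\ge4$ or $g\ge5$.

\subsection{Projective models}
We recall the following facts, which hold for singular $X$ as well (see~\cite{fujita}, \cite{shin}, \cite{PCS} and~\cite[\S\S2, 4]{rationality}).
\begin{itemize}
\item In index $2$, the threefold $X$ is a sextic in $\PP(1,1,1,2,3)$ if $d=1$, a quartic in $\PP(1,1,1,1,2)$ if $d=2$, and a cubic in $\PP^4$ if $d=3$. If $d\ge4$, then $L$ is very ample and the ideal of $X$ is generated by quadrics.
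\item In index $1$, the base locus of $|L|$ is empty, or a point, or a smooth rational curve in the smooth locus of $X$. If it is empty, then $|L|$ defines an embedding or a double cover of a threefold of minimal degree $g-1$.
\item In index $1$ with $|L|$ free, $X$ is a sextic in $\PP(1,1,1,1,3)$ if $g=2$. If $g=3$, it is a quartic in $\PP^4$ or a complete intersection of type $(2,4)$ in $\PP(1,1,1,1,1,2)$.
\item In index $1$ with $L$ very ample, $X$ is a complete intersection of type $(2,3)$ if $g=4$, and of type $(2,2,2)$ if $g=5$ and the ideal is generated by quadrics. If $g\ge5$, the ideal is generated by quadrics and cubics. If the cubics are needed, then the quadrics cut out a fourfold of minimal degree $g-2$.
\end{itemize}

\begin{lemma}\label{models}
Either $j(G)\le432\,000$, or $d\ge4$, or $g\ge5$. In the last two cases we may assume that $L$ is very ample and that the ideal of $X$ is generated by quadrics.
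\end{lemma}

\begin{proof}
Assume first that $X$ has index $1$ and that $|L|$ has base points. If the base locus is a point, then $G\subset\GL_4(\CC)$. If it is a curve, a subgroup of index at most $12$ fixes a smooth point, and $j(G)\le12^2\cdot360$. So from now on $|L|$ is free in index $1$.

The group of pairs formed by an element $x\in G$ and an isomorphism $x^*L\simeq L$ is a central extension of $G$ by $\CC^\times$. It contains a finite subgroup $\tilde G$ which surjects onto $G$. This subgroup acts faithfully on $R=\bigoplus_mH^0(X,mL)$, hence on the graded space $R_+/R_+^2$ of minimal generators. If the index is at least $3$, or $d\le3$, or $g\le3$, this space has dimension at most $5$ in degree one and at most $1$ in each other degree. Then $j(G)\le25\,920$ by Lemma~\ref{linear}.

Assume now that $X$ has index $1$ and $g\ge4$. Suppose that $L$ is not very ample, or that $g\ge5$ and cubics are needed. We get a $G$-invariant variety of minimal degree at least $3$. It is a rational normal scroll (possibly a cone) or a cone over the Veronese surface. In the first case it has a unique ruling by linear spaces of codimension one. This gives a $G$-invariant pencil of surfaces $D$ on $X$, which are double planes or have degree at most $3$. The class of $D$ is a multiple of $L$, so $3\ge L^2\cdot D\ge2g-2$, which is absurd. In the second case the vertex has dimension at most $1$, so $L$ is twice a Weil divisor class. That class is $\QQ$-Cartier, hence Cartier, which is again absurd.

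It remains to treat $g=4$. Then $G\subset\PGL_6(\CC)$ preserves the unique quadric containing $X$, whose rank $r$ is at least $3$. If $r=6$, the quadric is $\Gr(2,4)$, and a subgroup of index at most $2$ embeds in $\PGL_4(\CC)$. If $r<6$, the representation of $\tilde G$ is the sum of the kernel of the quadric and of a complement. For $r=5$, $4$, $3$, Lemmas~\ref{linear} and~\ref{quadric} bound $c(G)$ by $25\,920$, $60\cdot7\,200$ and $360^2$ respectively.
\end{proof}

In the rest of this section, $X\subset\PP^n$ is embedded by $|L|$ and its ideal is generated by quadrics. We have $5\le n\le13$, and $n=13$ only if $L=-K_X$ and $g=12$.

\subsection{Singular intersections of quadrics}

\begin{pro}\label{node}
Let $H\subset G$ be the stabilizer of a singular point $P\in X$. Then $c(H)\le360$.
\end{pro}

\begin{proof}
Let $\mg$ be the maximal ideal of the local ring at $P$ and let $V=(\mg/\mg^2)^*$. Then $\dim V=4$ and $\mg^2/\mg^3=\Sym^2V^*/\CC q$, where $q\ne0$ is the equation of the tangent cone. Assume that $c(H)>360$. By Lemma~\ref{quadric}, the group $H\subset\GL(V)$ acts irreducibly on $V$ and on the $9$-dimensional space $\mg^2/\mg^3$, and it contains $\iota=-\mathrm{Id}$ as a commutator.

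Set $W=H^0(X,L)$ and $W_i=H^0(X,\mg^iL)$. Choose a basis $x_0,x_1,\dots,x_4,y_1,\dots,y_s$ of $W$ such that $y_1,\dots,y_s$ span $W_2$, and $x_1,\dots,x_4$ span a complement of $W_2$ in $W_1$. The embedded tangent space at $P$ is $\{y=0\}$. So every quadric containing $X$ has the form
$$
x_0\,\ell(y)+\alpha(x)+\beta(x,y)+\gamma(y),\qquad x=(x_1,\dots,x_4),
$$
where $\ell$ is linear, $\alpha$ and $\gamma$ are quadratic and $\beta$ is bilinear. Since these quadrics generate the ideal, every linear form $\ell$ in $y$ occurs. Dividing by $x_0^2$, we get
\begin{equation}\label{second}
\ell(y/x_0)+\alpha(x/x_0)\in\mg^3.
\end{equation}

The subspace $W_2/W_3$ of $\mg^2/\mg^3$ is $H$-stable, so it is zero or the whole space. If it is zero, then~\eqref{second} shows that every $\alpha$ is a multiple of $q$. So $X$ contains the threefold $\{y=0,\ q(x)=0\}$ and is equal to it, which contradicts $n\ge5$. Hence $s\ge9$. As $n=4+s\le13$, we get
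$$
s=9,\qquad W_3=0,\qquad L=-K_X,\qquad L^3=22.
$$

Now $H$ acts naturally on $L$ and on $W$, and we may choose the basis so that $\CC x_0$ and $\langle x_1,\dots,x_4\rangle$ are $H$-stable. Being a commutator, $\iota$ acts trivially on the fibre of $L$ at $P$. So it fixes $x_0$ and the $y_i$, and it changes the sign of $x_1,\dots,x_4$. The base locus on $X$ of the $\iota$-invariant sections is therefore $X\cap\Pi$, where $\Pi=\{x_0=0,\ y=0\}\simeq\PP(V)$. It is defined in $\Pi$ by the forms $\alpha$. By~\eqref{second}, these forms span a space of dimension at least $9$. Two distinct points impose independent conditions on the $10$-dimensional space of quadrics of $\Pi$, so $X\cap\Pi$ has at most one point. It is $H$-stable and $V$ is irreducible, so it is empty.

Thus the $\iota$-invariant sections generate $L$. In particular $\iota$ acts trivially on the fibre of $-K_X$ at each of its fixed points. It cannot fix a divisor pointwise, since it would act by $-1$ on this fibre at a general point of the divisor. So its fixed locus has dimension at most $1$. Two general invariant sections then cut out a smooth curve $C$, which avoids both $\mathrm{Sing}(X)$ and the fixed locus. By adjunction, $\deg K_C=L^3=22$. But $\iota$ acts freely on $C$, so $\deg K_C=2\deg K_{C/\iota}$ is divisible by $4$. This is a contradiction.
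\end{proof}

\begin{proof}[Proof of Proposition~\ref{rank1} for singular $X$]
By~\eqref{count}, there are at most $33$ singular points. So $j(G)\le33^2\cdot360=392\,040$ by Proposition~\ref{node}.
\end{proof}

\subsection{Smooth intersections of quadrics}
We will use Xiao's theorem~\cite{xiao}: a minimal surface $S$ of general type has at most $42^2K_S^2$ automorphisms.

\begin{proof}[Proof of Proposition~\ref{rank1} for smooth $X$]
We distinguish three cases.

\medskip

\noindent{\bf Assume that $g=5$.} The group $G$ acts on the net of quadrics through $X$. It preserves the discriminant $\{\Delta=0\}\subset\PP^2$, a reduced septic with at most nodes~\cite[Proposition~1.2 and Chapter~VI]{prym}. Let $K$ be the kernel of this action. A general pencil in the net has seven distinct singular members, so it can be diagonalized, and their vertices are the seven coordinate points. These points are fixed by $K$, so $K$ is abelian. Every element of $G/K$ lifts to the surface $w^7=\Delta$ in $\PP^3$. This surface has only $A_6$ singularities, so its minimal resolution is a minimal surface of general type with $K^2=63$. Hence $j(G)\le|G/K|\le42^2\cdot63=111\,132$.

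\medskip

\noindent{\bf Assume that $g=6$.} The Gushel map $X\to\Gr(2,5)$ is canonical, hence equivariant. It is an embedding or a double cover of the smooth quintic del Pezzo threefold~\cite[\S2]{DK}. In the first case $G\subset\PGL_5(\CC)$. In the second, $G$ maps to the automorphism group $\PGL_2(\CC)$ of that threefold~\cite[Theorem~1.1.2]{KPS} with kernel of order at most $2$. The preimage of a cyclic subgroup is abelian, so $a(G)\le12$.

\medskip

\noindent{\bf Assume that $d\ge4$ or $g\ge7$.} By~\cite[Theorem~1.1.1 and \S\S4.2--4.3]{KPS}, the group $G$ acts faithfully on the Hilbert scheme $S$ of lines (in index $2$) or of conics (in index $1$), and $S$ is one of the following surfaces.
\begin{itemize}
\item If $d=5$ or $g=12$, then $S=\PP^2$ and $j(G)\le360$.
\item If $d=4$ or $g=10$, then $S$ is an abelian surface. The quotient of $G$ by its translations embeds in $\GL_4(\ZZ)$, so $j(G)\le5\,760$ by Minkowski's bound.
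\item If $g=9$, then $S$ is ruled over a curve of genus $3$. By Hurwitz's bound, $j(G)\le168\cdot60$.
\item If $g=8$, then $S$ is minimal of general type with $K_S^2=45$. If $g=7$, then $S$ is the symmetric square of a curve of genus $7$, which is minimal of general type with $K_S^2=114$. In both cases $|G|\le42^2\cdot114=201\,096$.\qedhere
\end{itemize}
\end{proof}

\section{Gorenstein Fano threefolds of higher Picard number}

Assume now that $\rho=\rho(X)>1$. Prokhorov showed that $X_s$ belongs to one of eight families, and that $X$ and $X_s$ have the same nef cone~\cite[Theorem~1.2, Propositions~6.3 and~6.4]{gfano}. In each family the nef cone of $X_s$ is generated by $\rho$ classes $M_1,\dots,M_\rho$. They are the pull-backs of the hyperplane class under contractions onto the variety $B$ in the table below, where $Q\subset\PP^4$ is a quadric and the indices $i$, $l$, $m$ are distinct.
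$$
\begin{array}{c|c|l|c|l}
\rho&-K_X^3&\qquad X_s&B&\text{intersections}\\\hline
2&20&\text{blow-up of $\PP^3$ along a sextic curve}&\PP^3&M_i^3=1\\
2&28&\text{blow-up of $Q$ along a quartic curve}&Q&M_i^3=2\\
2&48&\text{$(1,1)$-divisor in $\PP^2\times\PP^2$}&\PP^2&M_i^2M_l=1\\
2&12&\text{$(2,2)$-divisor, or double $(1,1)$-divisor}&\PP^2&M_i^2M_l=2\\
3&30&\text{intersection of three divisors in $(\PP^2)^3$}&\PP^2&M_i^2M_l=1\\
3&48&Y&\PP^1&M_iM_lM_m=1\\
3&12&\text{double cover of $Y$ with $(2,2,2)$ branch}&\PP^1&M_iM_lM_m=2\\
4&24&\text{$(1,1,1,1)$-divisor in $(\PP^1)^4$}&\PP^1&M_iM_lM_m=1
\end{array}
$$

\begin{lemma}
On $X$, the linear system $|M_i|$ defines a morphism $f_i:X\to B_i$ with connected fibres, where $B_i\simeq B$ if $B$ is a projective space, and $B_i$ is a quadric in $\PP^4$ otherwise.
\end{lemma}

\begin{proof}
By the base point free theorem, $M_i=f_i^*L_i$ for a contraction $f_i:X\to B_i$ and an ample line bundle $L_i$. The dimension $b$ of $B_i$ is the numerical dimension of $M_i$, and $h^0(L_i)=\chi(M_i)$ by Kawamata--Viehweg vanishing. So both are the same as on $X_s$. The same holds for the degree $L_i^b$. Indeed it equals $M_i^3$ if $b=3$, it equals $-\frac12K_X\cdot M_i^2$ if $b=2$, and $B_i\simeq\PP^1$ if $b=1$. Thus $(B_i,L_i)$ has $\Delta$-genus zero and degree $1$ or $2$, and the claim follows from~\cite[Chapter~I]{fujita}.
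\end{proof}

\begin{pro}\label{rank2}
Either $j(G)\le432\,000$, or $X\simeq Y$ and $G$ is conjugate in $\Aut(Y)$ to $G_{\AG_3}$ or $G_{\SG_3}$.
\end{pro}

\begin{proof}
The group $G$ permutes the $M_i$, and it does so transitively because $\Pic(X)^G$ has rank $1$. Let $G_0$ be the kernel of this action, so that $[G:G_0]\le\rho!$. Let $F_i$ be the image of $G_0$ in $\Aut(B_i)$. The pairs $(B_i,F_i)$ are isomorphic to each other.

\medskip

\noindent{\bf Assume that $\dim B=3$.} Then $f_1$ is birational and $G_0$ embeds in $\PGL_4(\CC)$ or $\PGL_5(\CC)$. So $j(G)\le2\cdot25\,920$.

\medskip

\noindent{\bf Assume that $B=\PP^2$.} If $v(F_1,\PP^2)\le12$, then $a(G_0)\le144$ by Lemma~\ref{fibration}, and $j(G)\le6\cdot144^2=124\,416$. So by Lemma~\ref{surface}(1) we may assume that the $F_i$ are primitive of order at most $360$.

If $\rho=2$, the map $(f_1,f_2)$ has degree at most $2$ onto its image. The kernel of $G_0\to F_1\times F_2$ has order at most $2$ and is normal in $G$. Hence $j(G)\le2\cdot360^2=259\,200$. If $\rho=3$, the map $(f_1,f_2)$ is birational onto a $G_0$-invariant divisor of bidegree $(1,1)$. The corresponding bilinear form is non-degenerate because $F_1$ is irreducible. It identifies $B_2$ with the dual of $B_1$, so $G_0\simeq F_1$ and $|G|\le6\cdot360$.

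\medskip

\noindent{\bf Assume that $B=\PP^1$.} The map $\varphi=(f_1,f_2,f_3):X\to Y$ is generically finite of degree $\delta=M_1M_2M_3\le2$. The kernel $N$ of $G_0\to F_1\times F_2\times F_3$ has order at most $\delta$. It is normal in $G$, being trivial when $\rho=4$.

If the $F_i$ are cyclic or dihedral, then $a(G_0)\le2\cdot8$ by Lemma~\ref{places}, and $j(G)\le24\cdot16^2$. If they are isomorphic to $\AG_4$ or $\SG_4$, then $j(G)\le[G:N]\le24\cdot24^3=331\,776$. If they are isomorphic to $\AG_5$, then $G_0/N\simeq\AG_5^s$ for some $s\le3$, and $j(G)\le24\cdot60^2$ unless $s=3$. So let $s=3$.

Suppose that $\rho=4$. Then $G_0\simeq\AG_5^3$ has exactly three maximal normal subgroups, and each of them is the kernel of one of the four maps $G_0\to F_i$. Since $G$ permutes these maps transitively, $3$ divides $4$, which is absurd. Hence $\rho=3$, and $\varphi$ is finite because $M_1+M_2+M_3$ is ample.

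Suppose that $\delta=2$. Then $-K_X=M_1+M_2+M_3$, so the branch divisor of $\varphi$ has tridegree $(2,2,2)$. It is invariant under $\AG_5^3$. This is impossible, since this group acts irreducibly on the forms of tridegree $(2,2,2)$.

Therefore $\varphi$ is an isomorphism, and after conjugation $G_0=I^3$. As $I$ is its own normalizer in $\PGL_2(\CC)$, we get $G=G_T$ for a transitive subgroup $T$ of $\SG_3$.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Final Remarks}\label{sec:final}

Theorem~\ref{main} holds over any algebraically closed field of characteristic zero. Indeed, $X$ and $G$ are defined over a countable algebraically closed subfield, which embeds in $\CC$, and the existence of an equivariant birational map to $Y$ descends to this subfield by specialization. To pass to other fields we need to recover the projections of $Y$ from the group action.

\begin{pro}\label{descent}
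Let $\Omega$ be an algebraically closed field of characteristic zero. Let $\sigma$ be an automorphism of the field $\Omega(Y)$ which preserves $\Omega$ and commutes with $I^3$. Then $\sigma$ preserves the function field of each factor of $Y$.
\end{pro}

\begin{proof}
Let $\mathcal D_1$ be the set of divisorial valuations $E$ of $\Omega(Y)$ such that:
\begin{itemize}
\item the residue field of $E$ is rational over $\Omega$;
\item $E$ is fixed by $1\times I\times I$;
\item some element of order $5$ of $I\times1\times1$ fixes $E$ and acts trivially on its residue field.
\end{itemize}
Define $\mathcal D_2$ and $\mathcal D_3$ similarly. These sets are preserved by $\sigma$.

The set $\mathcal D_1$ contains the twelve surfaces $\{p\}\times\PP^1\times\PP^1$, where $p$ is fixed by an element of order $5$ of $I$. Conversely, the centre on $Y$ of any $E\in\mathcal D_1$ lies in one of these surfaces. It is unirational and invariant under $I\times I$, so it is not a point. If it were a curve, it would dominate both factors, and $I\times I$ would act faithfully on a rational curve. This is impossible, so $\mathcal D_1$ consists exactly of these twelve surfaces.

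Let $D$ be the sum of the $36$ surfaces in $\mathcal D_1\cup\mathcal D_2\cup\mathcal D_3$. It has simple normal crossings, so the pair $(Y,\frac13D)$ is canonical~\cite[Corollary~2.31]{KM}. Hence $H^0(Y,3K_Y+D)$ is the space of rational tricanonical forms with at most simple poles along these $36$ valuations and no pole along any other divisorial valuation. So $\sigma$ acts semilinearly on this space. The divisor $3K_Y+D$ has tridegree $(6,6,6)$ and is very ample, so $\sigma$ comes from an automorphism of the scheme $Y$. This automorphism preserves each $\mathcal D_i$, hence each projection.
\end{proof}

\begin{theorem}\label{jordan}
Let $k$ be a field of characteristic zero.
\begin{enumerate}
\item If $X$ is a rationally connected threefold over $k$, then $J(\Bir(X))\le1\,296\,000$. If $X$ is not geometrically rational, then $J(\Bir(X))\le432\,000$.
\item If $5$ is a square and $-1$ is a sum of two squares in $k$, then
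$$
J(\Cr_3(k))=1\,296\,000.
$$
In particular, this holds when $k$ is algebraically closed.
\item For all other fields $k$, we have $J(\Cr_3(k))\le432\,000$.
\end{enumerate}
\end{theorem}

\begin{proof}
Statement (1) follows from Theorem~\ref{main} over $\bar k$. By~\cite[Proposition~1.1]{pgl2}, the condition in (2) holds if and only if $\PGL_2(k)$ contains $\AG_5$. In that case $\AG_5^3\rtimes\SG_3$ acts on $Y$ over $k$, and (2) follows from Example~\ref{example}.

Finally, let $G\subset\Cr_3(k)$ be a finite group with $j(G)>432\,000$. By Theorem~\ref{main}, we can identify $\bar k(\PP^3)$ with $\bar k(Y)$ in such a way that $G$ contains $I^3$. The group $\mathrm{Gal}(\bar k/k)$ commutes with $G$, so it preserves the function field of the first factor, by Proposition~\ref{descent}. Its invariants in this field form the function field of a smooth conic $C$ over $k$, on which $I$ acts faithfully. Since $k(C)\subset k(\PP^3)$, the conic has a rational point. Hence $\PGL_2(k)$ contains $\AG_5$, which proves (3).
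\end{proof}

\begin{thebibliography}{99}

\bibitem{prym} A. Beauville, \emph{Vari\'et\'es de Prym et jacobiennes interm\'ediaires}, Ann. Sci. \'Ec. Norm. Sup. \textbf{10} (1977), 309--391.

\bibitem{pgl2} A. Beauville, \emph{Finite subgroups of $\PGL_2(K)$}, Contemp. Math. \textbf{522} (2010), 23--29.

\bibitem{birkar} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021), 347--405.

\bibitem{CD} A. Chermak and A. Delgado, \emph{A measuring argument for finite groups}, Proc. Amer. Math. Soc. \textbf{107} (1989), 907--914.

\bibitem{collins} M. J. Collins, \emph{On Jordan's theorem for complex linear groups}, J. Group Theory \textbf{10} (2007), 411--423.

\bibitem{DK} O. Debarre and A. Kuznetsov, \emph{Gushel--Mukai varieties: classification and birationalities}, Algebr. Geom. \textbf{5} (2018), 15--76.

\bibitem{DI} I. Dolgachev and V. Iskovskikh, \emph{Finite subgroups of the plane Cremona group}, Progr. Math. \textbf{269}, Birkh\"auser, 2009, 443--548.

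\bibitem{fujita} T. Fujita, \emph{Classification theories of polarized varieties}, Cambridge Univ. Press, 1990.

\bibitem{isaacs} I. M. Isaacs, \emph{Finite group theory}, Amer. Math. Soc., 2008.

\bibitem{IP} V. Iskovskikh and Yu. Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. \textbf{47}, Springer, 1999.

\bibitem{JR} P. Jahnke and I. Radloff, \emph{Terminal Fano threefolds and their smoothings}, Math. Z. \textbf{269} (2011), 1129--1136.

\bibitem{kawamata} Y. Kawamata, \emph{Crepant blowing-up of $3$-dimensional canonical singularities and its application to degenerations of surfaces}, Ann. of Math. \textbf{127} (1988), 93--163.

\bibitem{KMMT} J. Koll\'ar, Y. Miyaoka, S. Mori and H. Takagi, \emph{Boundedness of canonical $\QQ$-Fano $3$-folds}, Proc. Japan Acad. Ser. A \textbf{76} (2000), 73--77.

\bibitem{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

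\bibitem{KPS} A. Kuznetsov, Yu. Prokhorov and C. Shramov, \emph{Hilbert schemes of lines and conics and automorphism groups of Fano threefolds}, Jpn. J. Math. \textbf{13} (2018), 109--185.

\bibitem{mori} S. Mori, \emph{On $3$-dimensional terminal singularities}, Nagoya Math. J. \textbf{98} (1985), 43--66.

\bibitem{namikawa} Y. Namikawa, \emph{Smoothing Fano $3$-folds}, J. Algebraic Geom. \textbf{6} (1997), 307--324.

\bibitem{popov} V. L. Popov, \emph{Jordan groups and automorphism groups of algebraic varieties}, arXiv:1307.5522.

\bibitem{simple} Yu. Prokhorov, \emph{Simple finite subgroups of the Cremona group of rank $3$}, J. Algebraic Geom. \textbf{21} (2012), 563--600.

\bibitem{gfano} Yu. Prokhorov, \emph{$G$-Fano threefolds, II}, Adv. Geom. \textbf{13} (2013), 419--434; numbering as in arXiv:1101.3854.

\bibitem{rationality} Yu. Prokhorov, \emph{Rationality of Fano threefolds with terminal Gorenstein singularities, I}, Proc. Steklov Inst. Math. \textbf{307} (2019), 210--231.

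\bibitem{survey} Yu. Prokhorov, \emph{Finite groups of birational transformations}, European Congress of Mathematics, EMS Press, 2023; arXiv:2108.13325.

\bibitem{PS16} Yu. Prokhorov and C. Shramov, \emph{Jordan property for Cremona groups}, Amer. J. Math. \textbf{138} (2016), 403--418.

\bibitem{PS17} Yu. Prokhorov and C. Shramov, \emph{Jordan constant for Cremona group of rank $3$}, Mosc. Math. J. \textbf{17} (2017), 457--509.

\bibitem{PCS} V. Przyjalkowski, I. Cheltsov and C. Shramov, \emph{Hyperelliptic and trigonal Fano threefolds}, Izv. Math. \textbf{69} (2005), 365--421.

\bibitem{reid} M. Reid, \emph{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. \textbf{46} (1987), Part 1, 345--414.

\bibitem{serre} J.-P. Serre, \emph{A Minkowski-style bound for the orders of the finite subgroups of the Cremona group of rank $2$ over an arbitrary field}, Mosc. Math. J. \textbf{9} (2009), 183--198.

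\bibitem{shin} K.-H. Shin, \emph{$3$-dimensional Fano varieties with canonical singularities}, Tokyo J. Math. \textbf{12} (1989), 375--385.

\bibitem{weil} A. Weil, \emph{Remarks on the cohomology of groups}, Ann. of Math. \textbf{80} (1964), 149--157.

\bibitem{xiao} G. Xiao, \emph{Bound of automorphisms of surfaces of general type, I}, Ann. of Math. \textbf{139} (1994), 51--77; \emph{II}, J. Algebraic Geom. \textbf{4} (1995), 701--793.

\bibitem{yasinsky} E. Yasinsky, \emph{The Jordan constant for Cremona group of rank $2$}, Bull. Korean Math. Soc. \textbf{54} (2017), 1859--1871.

\bibitem{zaitsev} A. Zaitsev, \emph{Jordan constants of Cremona group of rank $2$ over fields of characteristic zero}, arXiv:2402.02177.

\end{thebibliography}

\end{document}
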